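\documentclass[fleqn,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\noindent\underline{Proof of #1.}\\}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\\}
\newcommand{\cqfd}{\hfill\rule{2mm}{2mm}\medskip}

\title{On non-uniqueness for the Boltzmann equation\\ with Haldane or Fermi-Dirac statistics.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\noindent\bf Abstract.}\hspace{0.1in}
The exclusion principle gives an a priori $L^\infty$ bound for the Boltzmann equation with Fermi-Dirac or Haldane statistics. For fermions with an integrable collision kernel, this bound implies uniqueness. We prove that uniqueness fails for hard spheres, for Maxwellian kernels, and for cutoff kernels of any homogeneity $-\frac13<\gamma\leq1$. In three space dimensions, infinitely many global strong solutions start from one datum of arbitrarily small mass and energy. They all conserve mass, momentum and energy, locally and globally, and satisfy the $H$-theorem. The exponent $-\frac13$ is the one at which the energy is scale invariant.

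\section{Exclusion statistics and the uniqueness problem.}

In Haldane's statistics \cite{H}, each particle blocks a fraction $\alpha\in\,]0,1]$ of a quantum state. The corresponding kinetic equation \cite{BBM} is
\begin{equation}\label{eq}
\partial_tf+v\cdot\nabla_xf=Q(f),\qquad f(0,x,v)=f_0(x,v),\qquad (t,x,v)\in\R_+\times\R^3\times\R^3,
\end{equation}
where $Q=Q^+-Q^-$ and
\begin{align*}
&Q^+(f)=F(f)\tilde\nu(f),\qquad \tilde\nu(f)=\int_{\R^3\times S^2}Bf'f'_*F(f_*)\,dv_*dn,\\
&Q^-(f)=f\nu(f),\qquad\quad\ \ \nu(f)=\int_{\R^3\times S^2}Bf_*F(f')F(f'_*)\,dv_*dn.
\end{align*}
Here $z=v-v_*$, $v'=v-(z\cdot n)n$, $v'_*=v_*+(z\cdot n)n$, and
\[
F(f)=(1-\alpha f)^\alpha(1+(1-\alpha)f)^{1-\alpha}.
\]
The case $\alpha=1$ is the Boltzmann-Fermi-Dirac, or Uehling-Uhlenbeck, equation. Since $F(\frac1\alpha)=0$, the values of $f$ stay in $[0,\frac1\alpha]$. The large data theory rests on this bound, and a basic question is whether it makes the Cauchy problem well posed.

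For $\alpha=1$, Dolbeault \cite{D} proved global existence and uniqueness for $B\in L^1(\R^3\times S^2)$. Lions \cite{Li} obtained global solutions for non-integrable kernels, without uniqueness. In the space-homogeneous case, conservative solutions of finite energy are unique for hard potentials \cite{LW,AP}. Space-dependent uniqueness results for such non-integrable kernels are perturbative, as in \cite{OW,ZL}. For $\alpha<1$, Arkeryd and Nouri \cite{AN1,AN2} constructed unique periodic strong solutions under, in particular, the condition $\int\sup_xf_0\,dv<\infty$. With three-dimensional velocities, their solutions are local in time in a slab for bounded kernels, and global in every dimension for kernels decaying like $|z|^{-3-\eta}$. For the related Landau-Fermi-Dirac equation with Coulomb interaction, Golding and Henderson \cite{GH} recently derived global regularity from the exclusion principle, and asked for which potentials this principle suffices.

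On the negative side, Wennberg \cite{W} found non-uniqueness for the classical homogeneous equation, through solutions with increasing energy. Two recent preprints of OpenAI \cite{O1,O2} prove non-uniqueness for the classical periodic hard-sphere equation, the second with local conservation laws. Their data have bounded velocities and unbounded amplitude. The exclusion principle forbids such data, since bounded velocities then give a bounded collision frequency.

This paper shows that uniqueness fails nevertheless. From \cite{O1} we take the idea of cold counter-streaming jets at shrinking scales, which amplify a vanishing seed of hot particles by branching. Here the jets must saturate the exclusion principle, and their speeds must tend to infinity. We use thin rotating discs of gas at zero temperature, which together form an exact, discretely self-similar, collisionless solution. Each disc is a zero temperature analogue of a global Maxwellian \cite{BGGL}. Deriving non-uniqueness from the instability of a self-similar solution follows the scheme of Jia and \v Sver\'ak \cite{JS}. For $\alpha<1$ there are two further obstacles. The function $F$ is not Lipschitz at the value taken in the discs, and the quartic terms of $Q$ do not cancel, so that weak limits are not enough.

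\section{The main results.}

Let $\cos\theta=n\cdot z/|z|$, $\theta\in[0,\pi]$. The kernel is a measurable function of $|z|$ and $|\cos\theta|$. We assume that for some $B_0>0$, $z_0\geq0$ and $\gamma\in\,]-\frac13,1]$,
\begin{equation}\label{hypB}
0\leq B\leq B_0|z|^\gamma|\cos\theta|,\qquad B=|z|^\gamma b(\theta)\quad\text{for }|z|\geq z_0,\qquad \int_{S^2}b\,dn>0.
\end{equation}
Hard spheres correspond to $B=|z||\cos\theta|$. The case $\gamma=0$ contains the kernels $b(\theta)\one_{|z|\geq z_0}$ with the angular truncations of \cite{AN2}. Write $f^\sharp(t,x,v)=f(t,x+tv,v)$.

\begin{definition}
A function $f$ with values in $[0,\frac1\alpha]$ is a global strong solution to (\ref{eq}) if $f(0)=f_0$,
\[
f^\sharp\in C^1(\R_+;L^1(\R^6)),\qquad Q^\pm(f)^\sharp\in C(\R_+;L^1(\R^6)),\qquad \frac{d}{dt}f^\sharp=Q(f)^\sharp .
\]
\end{definition}

\begin{theorem}\label{th1}
Let $0<\alpha\leq1$ and $m_0>0$, and assume (\ref{hypB}). There is a datum $f_0=\frac1\alpha\one_S$, where $S$ is a countable union of disjoint ellipsoids in $\R^6$, for which (\ref{eq}) has infinitely many global strong solutions. The datum has bounded support in $x$, its mass and energy can be taken arbitrarily small, and
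\[
\int(1+|v|)^lf_0\,dxdv<\infty\qquad\text{for all }l<3+3\gamma.
\]
One of the solutions is $f_0(x-tv,v)$, and all of them satisfy
\begin{equation}\label{decay}
|f-f_0(x-tv,v)|+Q^+(f)+Q^-(f)\leq C\Big(\big(1+\tfrac1t\big)(1+|x-tv|)+|v|\Big)^{-m_0}.
\end{equation}
\end{theorem}

Set $P=ff_*F(f')F(f'_*)$, $P'=f'f'_*F(f)F(f_*)$ and $\Psi(f)=\int_0^f\log\frac{F(u)}u\,du$.

\begin{theorem}\label{th2}
The solutions of Theorem \ref{th1} conserve mass, momentum and energy, and satisfy the corresponding local conservation laws. For $0\leq t_1<t_2$,
\[
\int\Psi(f(t_2))\,dxdv\geq\int\Psi(f(t_1))\,dxdv+\frac14\int_{t_1}^{t_2}\!\!\int B(P'-P)\log\frac{P'}{P}\,dndv_*dvdxdt .
\]
\end{theorem}

\noindent\underline{\bf Remarks.}\\
For $B=|z|^\gamma b(\theta)$, the equation and the bound $f\leq\frac1\alpha$ are invariant under
\begin{equation}\label{scal}
f\mapsto f(\mu^{3+\gamma}t,\mu^{2+\gamma}x,v/\mu).
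\end{equation}
This multiplies the moment of order $l$ by $\mu^{l-3-3\gamma}$. Theorem \ref{th1} thus covers the whole range $\gamma\leq1$ in which the energy is supercritical, and $f_0$ has all supercritical moments. For hard spheres these are the moments of order less than six.\\
The solutions can also separate at a positive time, starting from a datum with bounded mass and energy densities. See the end of Section \ref{s7}.\\
The theorems concern the whole space. Nothing is claimed for the torus or for $\gamma\leq-\frac13$. The datum has $\int\sup_xf_0\,dv=\infty$.

\medskip
The collisionless solution is built in Section \ref{s3}, and its linear instability is proved in Section \ref{s4}. Section \ref{s5} controls nonlinear approximations which follow this instability. Theorem \ref{th1} is proved in Section \ref{s6} and Theorem \ref{th2} in Section \ref{s7}.

\section{Preliminaries on collisions and a collisionless solution.}\label{s3}

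Write $D_t=\partial_t+v\cdot\nabla_x$, $y=x-tv$, $\br v=(1+|v|^2)^{1/2}$ and $x=(x_\perp,x_3)$. The signs $\lesssim$ and $\asymp$ denote bounds up to constants. A dilation of $(t,x)$ allows us to replace (\ref{eq}) by
\begin{equation}\label{eqk}
D_tf=\kappa Q(f),
\end{equation}
with any $\kappa>0$. The function $F$ is concave, with $F(0)=1$, $F'\leq1$ and $F(f)\lesssim(1-\alpha f)^\alpha$.

\begin{lemma}\label{vertex}
Let $w$ stand for one of $v_*,v',v'_*$. For measurable $g,L\geq0$,
\begin{equation}\label{v1}
\int|z|^\gamma|\cos\theta|\,g(w)\one_{|z|\leq L(w)}\,dv_*dn\lesssim\int g(w)\frac{L(w)^{1+\gamma}}{|v-w|}\,dw.
\end{equation}
If $0\leq g\leq\frac1\alpha$, then
\begin{equation}\label{v2}
\int Bg'g'_*\,dv_*dn\lesssim\int|v-w|^\gamma g(w)\,dw .
\end{equation}
\end{lemma}
\pf{Lemma \ref{vertex}}
The case $w=v_*$ is clear. Otherwise $|v-w|=c|z|$, with $c=|\cos\theta|$ or $c=\sin\theta$. In both cases the law of $c$ under $|\cos\theta|dn$ is a multiple of $c\,dc$. By rotation invariance about $v$, the density of $w$ is at most a multiple of $|v-w|^\gamma\int_{c\geq|v-w|/L}c^{-2-\gamma}dc$. This gives (\ref{v1}). For (\ref{v2}), bound $g$ by $\frac1\alpha$ at whichever of $v',v'_*$ is nearer to $v$, and apply (\ref{v1}) to the other with $L(w)=\sqrt2|v-w|$.\cqfd

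Take parameters $0<a\leq\frac1{100}$, $A\geq1$ and $0<\lambda\leq a^2/A$. With $\omega=\lambda(a^{-2}-A^{-2})^{1/2}$, set
\[
q_0(y,v)=\frac{|v-e_1-\omega\,e_3\wedge y|^2}{\lambda^2}+\frac{(y_3-1)^2}{a^2}+\frac{|y_\perp|^2}{A^2}-1 .
\]
Let $O$ be the rotation by $\pi$ about $e_3$ and $r=1+10a$. For $j\in\Z$ set
\[
U_j=r^j,\qquad \ell_j=U_j^{-2-\gamma},\qquad t_j=U_j^{-3-\gamma},\qquad q_j(y,v)=q_0(O^jy/\ell_j,O^jv/U_j).
\]
The $j$-th \emph{disc} is $S_j=\{q_j<0\}$, and its \emph{zone} is $Z_j=\{q_j<3\}$. Through $y=x-tv$, both are viewed as sets of points $(t,x,v)$ invariant under the free flow. The projection of $Z_j$ on $x$ at time $t$ is $\Omega_j(t)$. The disc $S_j$ lies at height $\ell_j$ and moves with velocity close to $(-1)^jU_je_1$. For $t>0$ we use the self-similar variables
\[
U(t)=t^{-\frac1{3+\gamma}},\qquad X=\frac{x}{tU(t)},\qquad V=\frac v{U(t)},\qquad \mu=\frac{U_j}{U(t)} .
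\]

\begin{lemma}\label{discs}
For fixed $(t,x)$, each $q_j$ is a collision invariant. For each $t\in\R$, the sets $\Omega_j(t)$ are pairwise disjoint. Let $t>0$ and $x\in\Omega_j(t)$, and allow constants to depend on $a,A,\lambda,\kappa$. Then
\begin{equation}\label{pos}
|x|\asymp\ell_j+U_jt,\qquad\text{that is,}\qquad |X|\asymp\mu^{-2-\gamma}+\mu .
\end{equation}
The velocities in $Z_j$ have size $\asymp U_j$. The velocities in $S_j$ are at distance $\gtrsim U(t)\br X^{-3}$ from those outside $Z_j$. Finally, for all $v$,
\begin{equation}\label{rate}
\nu_j(t,x,v):=\int_{Z_j}|v-v_*|^\gamma dv_*\lesssim\frac{\br V}{t\,\br X\br\mu^{3}} .
\end{equation}
\end{lemma}
\pf{Lemma \ref{discs}}
Put $w=v-e_1$ and $\zeta=x-e_3-te_1$, so that $y-e_3=\zeta-tw$. The choice of $\omega$ gives
\[
\lambda^2(q_0+1)=|w|^2-2\omega\,w\cdot(e_3\wedge\zeta)+\lambda^2a^{-2}|\zeta-tw|^2 .
\]
Completing the square, with $J=(1+\lambda^2t^2/a^2)^{1/2}$ and some $u=u(t,x)$,
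\begin{equation}\label{square}
q_0=\frac{J^2}{\lambda^2}|v-u|^2+\frac1{J^2}\Big(\frac{\zeta_3^2}{a^2}+\frac{|\zeta_\perp|^2}{A^2}\Big)-1 .
\end{equation}
This is a collision invariant. On $Z_0$ we have $|v-e_1|\leq4\lambda A/a\leq 4a$. On $\Omega_j(t)$,
\begin{equation}\label{box}
|x_3-\ell_j|\leq2a\ell_j+2\lambda U_j|t|,\qquad |x_\perp-(-1)^jU_jte_1|\leq2A\ell_j+2aU_j|t| .
\end{equation}
Suppose that $\Omega_0(t)$ meets $\Omega_j(t)$ for some $j\geq1$. We have $U_j-1\geq9aU_j$ and $1-\ell_j\geq9a$. The second inequality in (\ref{box}) gives $U_j|t|\leq A/a$. The first then gives $9a\leq4a+4\lambda A/a\leq8a$, which is false. The other pairs follow by scaling.

For (\ref{pos}), use the first inequality in (\ref{box}) when $t\leq8At_j$ and the second when $t\geq8At_j$. By (\ref{square}), the section of $Z_j$ in the variable $V$ is a ball of radius $\lesssim\varrho:=\mu/(1+\mu^{3+\gamma})$. Its complement is at distance $\gtrsim\varrho\gtrsim\br X^{-3}$ from $S_j$. Hence $t\nu_j\lesssim\varrho^3(\br V+\mu)^\gamma$ if $\gamma\geq0$, and $t\nu_j\lesssim\varrho^{3+\gamma}$ if $\gamma<0$. In both cases this is $\lesssim\mu^{2+\gamma}\br V$ for $\mu\leq1$. It is $\lesssim\mu^{-4}\br V$ for $\mu\geq1$, because $(2+\gamma)(3+\gamma)>4$. With (\ref{pos}), this proves (\ref{rate}).\cqfd

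Define
\[
D=\frac1\alpha\sum_{j\geq0}\one_{S_j},\qquad D^i=\frac1\alpha\sum_{0\leq j\leq i}\one_{S_j},\qquad \bar D=\frac1\alpha\sum_{j\in\Z}\one_{S_j}.
\]
At most one disc is present at each $(t,x)$. If both incoming velocities of a collision lie in $S_j$, then $q_j'+q'_{j*}<0$, so that one outgoing velocity lies in $S_j$ and the collision is blocked. Hence $Q^\pm$ vanish on these three functions, and they solve (\ref{eqk}). The datum will be $f_0=D(0)$. Since $|S_j|=|S_0|U_j^{-3-3\gamma}$, its moments of order $l<3+3\gamma$ are finite. The energy is among them because $\gamma>-\frac13$.

\section{The linear equation for the hot particles.}\label{s4}

Let $H$ be the complement of $\bigcup_{j\in\Z}Z_j$, and $\bar B=|z|^\gamma b(\theta)$. Linearizing about $\bar D$, and discarding the particles which fall into a zone, leads to
\begin{equation}\label{lin}
D_th+\bar\nu h=\one_HKh,
\end{equation}
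where
\[
\bar\nu=\kappa\int\bar B\bar D_*F(\bar D')F(\bar D'_*)\,dv_*dn,\qquad Kh=\kappa F(\bar D)\int\bar B(h'\bar D'_*+\bar D'h'_*)F(\bar D_*)\,dv_*dn .
\]
The weak form is
\begin{equation}\label{weaklin}
\int(\one_HKh-\bar\nu h)\varphi\,dv=\kappa\int\bar Bh\bar D_*F(\bar D')F(\bar D'_*)\big((\one_H\varphi)'+(\one_H\varphi)'_*-\varphi\big)\,dvdv_*dn .
\end{equation}
Thus a particle moves freely and collides at rate $\bar\nu$. It is then replaced by those of the two outgoing particles which lie in $H$. For $k\geq1$ introduce
\[
w_k=\br V^{k+1}+\br X^k,\qquad \|g\|_t=\int|g|\,w_1(t,x,v)\,dxdv .
\]

\begin{lemma}\label{weights}
It holds that $tD_tw_k\leq2kw_k$. For $x\in\Omega_j(t)$,
\begin{equation}\label{prod}
t\int_{Z_j\times S^2}|z|^\gamma(w_k'+w'_{k*}-w_k)_+\,dv_*dn\lesssim\br V^k+\br V\br X^{k-1}.
\end{equation}
The right-hand side is $o(w_k)$ as $|X|+|V|\to\infty$.
\end{lemma}
\pf{Lemma \ref{weights}}
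The first claim follows from $tD_tV=\frac{V}{3+\gamma}$ and $tD_tX=V-\frac{2+\gamma}{3+\gamma}X$. Conservation of energy and $|V_*|\lesssim\mu$ give
\[
w_k'+w'_{k*}-w_k\lesssim\br V^{k-1}\br\mu^2+\br\mu^{k+1}+\br X^k .
\]
Multiply by (\ref{rate}) and use $\br\mu\lesssim\br X$. The last claim follows from Young's inequality, since $\frac1{k+1}+\frac{k-1}k<1$.\cqfd

Iterating Duhamel's formula expands the solution of (\ref{lin}) as a sum of nonnegative terms, indexed by collision histories. By Lemma \ref{weights}, the series converges in every $L^1(w_k)$. It defines a positive propagator $\mathcal P(t,s)$, whose norm $G(t,s)$ from $\|\cdot\|_s$ to $\|\cdot\|_t$ is at most $(t/s)^C$. Solutions with all moments finite are unique, since their absolute values are subsolutions. They are therefore given by Duhamel's formula for $\mathcal P$ when a source is present.

The scaling which shifts $j$ by $-2$ multiplies time by $\tau=r^{2(3+\gamma)}$. It preserves $X$, $V$ and (\ref{lin}), so that $G(\tau t,\tau s)=G(t,s)$. Define the growth exponent
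\[
N=\inf\Big\{p\geq0;\ \sup_{0<s\leq t}(s/t)^pG(t,s)<\infty\Big\}<\infty .
\]

\begin{lemma}\label{amplify}
The parameters $a,A,\lambda,\kappa$ can be chosen, depending only on $\alpha,\gamma,b$ and a prescribed number $N_0$, so that $N\geq N_0$.
\end{lemma}
\pf{Lemma \ref{amplify}}
We follow the particles which move upwards through the discs.

\step{First step: a weight which increases in collisions.}
Let $v_*=u\in\{e_1,-e_1\}$, $v_3\geq0$ and $\phi(v)=(v_3)_+^{1/2}$. Then $v'_3+v'_{*3}=v_3$. Hence $\phi'+\phi'_*-\phi\geq0$, with equality only if $v_3'v'_{*3}=0$, which holds for a null set of $n$. The integral of this expression against $b\,dn$ is a continuous function of $z$, homogeneous of degree $\frac12$. By compactness,
\[
\int b\,(\phi'+\phi'_*-\phi)\,dn\geq2c_1|z|^{1/2},\qquad c_1>0 .
\]
For $M$ large and $\eta$ small, consider the Lipschitz function
\[
\psi(v)=(\phi(v)-\sqrt\eta)_+\min\{1,(M+1-|v|)_+\},
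\]
and set $\mathcal L_u(v)=|z|^\gamma\int b\,(\psi'+\psi'_*-\psi)\,dn$. Let $\psi(v)>0$, so that $\eta\leq|z|\leq M+2$. An outgoing speed exceeds $M$ only if $|z|\sin\theta>M-1$ or $|z||\cos\theta|>M-1$. These angles have $b\,dn$-measure $O(M^{-1})$. The cutoff at $M$ thus costs $O(M^{-1/2})$, and only when $|z|>M-1$. Fixing $M$ large, we get
\[
\mathcal L_u(v)\geq|z|^\gamma\big(c_1|z|^{1/2}-C\sqrt\eta\big).
\]
Hence $\mathcal L_u\geq-C\eta^{\gamma+1/2}$ for both values of $u$. For at least one of them $|z|\geq1$, and then $\mathcal L_u\geq c_1/2$ if $\eta$ is small. Since $\gamma>-\frac12$, for any $C_0\geq1$ we can fix $\eta$ so that, whenever $\psi>0$,
\begin{equation}\label{twobeams}
\tau_0\mathcal L_{e_1}+\tau_1\mathcal L_{-e_1}\geq\frac{c_1}{4}\min\{\tau_0,\tau_1\}\qquad\text{if }\tau_0,\tau_1>0,\quad C_0^{-1}\leq\tau_0/\tau_1\leq C_0 .
\end{equation}
Below, $C_0$ will be an absolute constant.

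\step{Second step: crossing two discs.}
Set $L=28M/\eta$, $A=12L$ and $\kappa=d\lambda^{-3}$. We choose $d$ large, then $a$ small, then $\lambda$ small. Let $\Pi_j$ be the plane $x_3=(1-4a)\ell_j$. A particle crossing $\Pi_j$ is given the weight $\psi(v/U_j)$ if it does so with $0\leq t\leq Lt_j$ and $|x_\perp|\leq L\ell_j$. Otherwise its weight is zero.

Consider a particle of positive weight on $\Pi_1$. Keep only the histories with at most one collision before $\Pi_{-1}$, and with $\psi(\cdot/U_{-1})>0$ on arrival. The two planes are at most $70a$ apart, and along these histories $v_3\geq\eta/2$ and $|v|\leq2M$. Since $t_{-1}-t_1\geq10a$ and $\ell_{-1}-\ell_1\geq10a$, the conditions on $t$ and $x_\perp$ hold again on $\Pi_{-1}$.

These histories stay in $\{t\leq2L,\ |x_\perp|\leq2L\}$. For small $\lambda$, only $\Omega_0$ and $\Omega_1$ meet this region between the two planes. Indeed, by (\ref{box}), $\Omega_j(t)$ with $j\geq2$ can meet $|x_\perp|\leq2L$ only while $U_jt\leq CA$, and it is then below $\Pi_1$. The sets with $j\leq-1$ are above $\Pi_{-1}$. Moreover, the two discs are crossed within half of their radius.

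For $j=0,1$, let $\tau_j$ be the time integral of $\frac\kappa\alpha\int\one_{S_j}dv_*$ along the incoming straight line. By (\ref{square}), $\alpha\tau_j$ lies between two absolute multiples of $da/v_3$. This determines $C_0$. As $\lambda\to0$, the velocities in $Z_j$ converge to $(-1)^jU_je_1$. The proportion of blocked collisions then tends to zero, and the outgoing particles which we keep lie in $H$. The probability of a collision between the planes is $O(da)$. The expected total weight on $\Pi_{-1}$ is therefore at least
\[
\big(\psi+\tau_0\mathcal L_{e_1}+\tau_1\mathcal L_{-e_1}\big)(v/U_1)-C_1a-C_2d^2a^2-o(1),\qquad\lambda\to0,
\]
uniformly in the incoming particle. Here $C_1a$ accounts for the change from $\psi(v/U_1)$ to $\psi(v/U_{-1})$, and $C_1,C_2$ do not depend on $d\geq1$, $a$ or $\lambda$. By (\ref{twobeams}), the two collision terms add up to at least $c_2da$. With the stated order of choices, and since $\psi$ is bounded, the expected weight is multiplied by at least $1+c_3da$. The constant $c_3>0$ is independent of $d$.

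\step{Third step: iteration.}
Start at a small time $s$ from a bounded, compactly supported $g\geq0$, located just below $\Pi_1$, whose particles reach $\Pi_1$ with positive weight. Let $h=\mathcal P(\cdot,s)g$, and let $\Phi_j$ be the total weight crossing $\Pi_j$. By self-similarity, $\Phi_{1-2l}\geq(1+c_3da)^l\Phi_1$, and $\Phi_1>0$.

Each particle counted in $\Phi_j$ is either initial or born before time $Lt_j$. By (\ref{rate}), $\|Kh\|_{L^1}\lesssim\|h\|_t/t$. Hence, for $j\leq1$,
\[
\Phi_j\lesssim\|g\|_{L^1}+\int_s^{Lt_j}\|h(t)\|_t\,\frac{dt}t\lesssim t_j^{N+1}.
\]
Since $t_{1-2l}\leq(1+10a)^{8l}$, letting $l\to\infty$ gives $N+1\geq c_3d/160$ when $da$ is small.\cqfd

The next lemma shows that nearly optimal growth is achieved by bounded data. It uses a splitting of the gain term as in \cite{GMM}, and the smoothing effect of two successive collisions as in \cite{G}. For a centred ball $\mathcal C$ in the variables $(X,V)$, set
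\[
g^{\mathcal C}_s=(sU(s)^2)^{-3}\one_{\mathcal C}\one_H .
\]
Its mass is at most $|\mathcal C|$, and $g_s^{\mathcal C}\leq s^{-2}$ for $s\leq1$.

\begin{lemma}\label{seeds}
Let $4\leq p<N$. There are a ball $\mathcal C$ and $c_0>0$ with the following property. For every $T\in\,]0,1]$ there are arbitrarily small $s>0$ and solutions $h^0$ of (\ref{lin}) on $[s,T]$ such that
\begin{equation}\label{seed}
0\leq h^0(s)\leq s^pg^{\mathcal C}_s,\qquad\|h^0(t)\|_t\leq t^p\quad(s\leq t\leq T),\qquad\|h^0(T)\|_T\geq c_0T^p .
\end{equation}
\end{lemma}
\pf{Lemma \ref{seeds}}
We first show that for some ball $\mathcal C$,
\begin{equation}\label{unb}
\sup_{s\leq t}\,(s/t)^p\|\mathcal P(t,s)g_s^{\mathcal C}\|_t=\infty .
\end{equation}
Suppose that this supremum is finite for every ball. By Lemma \ref{weights}, there is a ball $\mathcal C_1$ outside which collisions increase $w_1$ at a rate at most $w_1/t$. Collisions of particles in $\mathcal C_1$ produce particles in a ball $\mathcal C_2$. Fix $s_0<t$ and let $\Gamma=\sup_{s_0\leq s\leq t}(s/t)^pG(t,s)<\infty$. Let $\Gamma_0$ be the same quantity for data supported in $\mathcal C_2$.

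Let $\mathcal P_0$ be the propagator with $K$ replaced by $K\one_{\mathcal C_1^c}$. Its norm is at most $(t/s)^3$, and
\[
\mathcal P(t,s)=\mathcal P_0(t,s)+\int_s^t\mathcal P(t,\sigma)\one_HK\one_{\mathcal C_1}\mathcal P_0(\sigma,s)\,d\sigma .
\]
The operator $K\one_{\mathcal C_1}$ has norm $\lesssim1/\sigma$. Since $p\geq4$, it follows that $\Gamma\leq C+C\Gamma_0$.

Now let $g\geq0$ be supported in $\mathcal C_2$ with $\|g\|_s=1$, and let $L$ be large. By scaling, assume that $s\in[1,\tau]$. The case $t\leq Ls$ is covered by $G\leq L^C$. For $t\geq Ls$, denote by $g_0$ and $g_1$ the contributions of the histories with no collision and with one collision. Then
\[
\mathcal P(t,s)g=\mathcal P(t,Ls)(g_0+g_1)(Ls)+\int_s^{Ls}\mathcal P(t,\sigma)\one_HKg_1(\sigma)\,d\sigma .
\]
On the support of $g_0(\sigma)$ we have $|X|+|V|\lesssim(\sigma/s)^{3/8}$. A first collision at time $\sigma$ thus produces a total weight $w_1\lesssim(\sigma/s)^2$, and a particle has at most one first collision. As $tD_tw_1\leq2w_1$, we get $\|(g_0+g_1)(Ls)\|_{Ls}\leq CL^2$, with $C$ independent of $L$.

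On $[s,Ls]$, the functions $g_0$, $g_1$ and $Kg_1$ are supported in a compact set depending on $L$. There, by (\ref{v1}), the kernel of $K$ is at most $C_L/|v-w|$. Remove the histories in which $|v-w|<e$ in one of the two collisions, or in which the two collision times are less than $e$ apart. Their contribution to $\int_s^{Ls}\|Kg_1\|_\sigma d\sigma$ is at most $C_Le$. The remaining part of $Kg_1(\sigma,x,v)$ is at most
\[
C_{L,e}\int_s^{\sigma-e}\!\!\int\!\!\int g_0(\sigma',x-(\sigma-\sigma')w,w_*)\,dw_*dwd\sigma'\leq C'_{L,e},
\]
by the change of variables $w\mapsto x-(\sigma-\sigma')w$. After multiplication by $\one_H$, this part is bounded by a multiple of $g_\sigma^{\mathcal C}$ for some ball $\mathcal C$. Our assumption therefore gives
\[
\Gamma_0\leq(CL^{2-p}+C_Le)\Gamma+C''_{L,e}.
\]
Taking $L$ large and then $e$ small bounds $\Gamma$ independently of $s_0$ and $t$. This contradicts $p<N$ and proves (\ref{unb}).

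By (\ref{unb}), there are $s<t^*$ for which $Y=\sup_{s\leq t\leq t^*}(s/t)^p\|\mathcal P(t,s)g_s^{\mathcal C}\|_t$ is arbitrarily large and is attained, up to a factor $2$, at $t=t^*$. Then $t^*/s\to\infty$ as $Y\to\infty$. Rescale so that $t^*\in[T,\tau T[$, and take $h^0=s^pY^{-1}\mathcal P(\cdot,s)g_s^{\mathcal C}$. The last inequality in (\ref{seed}) follows from $G(t^*,T)\leq\tau^C$.\cqfd

\section{Control of the approximations.}\label{s5}

Let $m=\max\{30,m_0+4\}$ and $\beta=\alpha/4$. For an integer $k$ set
\[
l_1=\tfrac12(k-1),\qquad l_2=\beta l_1-10,\qquad l_3=\beta l_2-6 .
\]
Fix $k$ so large that $\alpha l_3\geq m$. With $c_*=\alpha\beta^2/4$, use Lemma \ref{amplify} to fix the discs so that
\[
p:=N-\tfrac14\geq k/c_* .
\]
In particular $k\geq15$ and $p\geq64k$.

For $i\geq1$, let $Q_i$ be the operator $Q$ with $B$ and $F$ replaced by
\[
B_i=B\one_{|z|\leq i},\qquad F_i(f)=\min\{F(f),i(1-\alpha f)\} .
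\]
For $\eps>0$ small, and $T,s,h^0$ as in Lemma \ref{seeds}, let $f$ solve
\begin{equation}\label{approx}
D_tf=\kappa Q_i(f),\quad t\geq s,\qquad f(s)=D^i(s)+\eps h^0(s).
\end{equation}
The kernel $B_i$ is integrable and $F_i$ is Lipschitz, with $F_i(\frac1\alpha)=0$. The contraction argument of \cite{D}, \cite[Lemma 3.1]{AN2} thus gives a unique global solution with values in $[0,\frac1\alpha]$. By (\ref{v2}), all its moments in $(x,v)$ are finite and continuous in time. For a test function $\varphi$,
\begin{equation}\label{weak}
\int Q_i(f)\varphi\,dv=\frac12\int B_iff_*F_i(f')F_i(f'_*)(\varphi'+\varphi'_*-\varphi-\varphi_*)\,dvdv_*dn .
\end{equation}

In this section $0\leq j\leq i$. A particle is \emph{cold} if it lies in one of these zones $Z_j$, and \emph{hot} otherwise. Let $H^i$ be the set of hot states, and put
\[
h=f\one_{H^i},\qquad\delta=|f-D^i| .
\]
Note that $|F_i(f)-F(D^i)|\lesssim\delta^\alpha$. Let $R$ be equal to $\nu(f)$ on the discs of $D^i$ and to $\tilde\nu(f)$ elsewhere, both computed with $B_i$ and $F_i$. Then
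\begin{equation}\label{dR}
D_t\delta\lesssim R .
\end{equation}
Finally, set
\[
\Lambda=\big((1+t^{-2})(1+|y|^2)+|v|^2\big)^{1/2},\qquad\Lambda_j=U_j+t^{-1},\qquad\bar t=\min\{t,1\}.
\]
The function $\Lambda^2$ is a collision invariant and decreases along characteristics. By Lemma \ref{discs},
\begin{equation}\label{Lam}
\Lambda\lesssim\Lambda_j\ \text{ on }Z_j,\qquad\Lambda\gtrsim\Lambda_j\ \text{ for }x\in\Omega_j(t)\text{ and all }v .
\end{equation}

\begin{lemma}\label{apriori}
There are $T\in\,]0,1]$ and $\eps_0>0$ such that, for $\eps\leq\eps_0$ and $i\geq i(s)$,
\begin{align}
&\delta^\alpha+R\leq C\eps^{c_*}\bar t^{\,k}\Lambda^{-m},\qquad t\geq s,\label{pt}\\
&\tfrac12c_0\,\eps T^p\leq\|h(T)\|_T\leq2\eps T^p .\label{size}
\end{align}
The constant $C$ is independent of $\eps$, $s$ and $i$.
\end{lemma}
\pf{Lemma \ref{apriori}}
Let $E=1+|y|^2+|v|^2$, which is a collision invariant with $D_tE=0$. Put
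\[
\mathcal M(t)=\int hw_k\,dxdv,\qquad\tilde{\mathcal M}(t)=\int hE^{k/2}\,dxdv .
\]
We use a continuity argument, assuming that up to the time considered,
\begin{equation}\label{boot}
\|h\|_t\leq2\eps t^p\ \text{ and }\ \mathcal M\leq2K_1\eps t^p\quad\text{for }t\leq T,\qquad\tilde{\mathcal M}\leq2K_2\eps\quad\text{for }t\geq T.
\end{equation}
The constants are chosen in the order $K_1,T,K_2,\eps_0$. In estimates for $t\leq T$, implicit constants may depend on $K_1$, but not on $T$ or $K_2$. We shall use that
\begin{equation}\label{small-t}
\Lambda^k\lesssim t^{-k}w_k,\qquad\Lambda_j\lesssim\br X/t\ \text{ on }\Omega_j(t),\qquad t\leq T.
\end{equation}
For $t\geq T$, with constants depending on $T$, (\ref{pos}) and (\ref{rate}) give
\begin{equation}\label{large-t}
E\asymp\Lambda^2,\qquad\nu_j\lesssim t^{-3/2}\br vU_j^{-4}.
\end{equation}

\step{First step: the excitation energy of the discs.}
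Let
\[
I_j(t)=\int_{Z_j}q_j(f-D^i)\,dxdv=\int_{Z_j}|q_j|\,\delta\,dxdv,\qquad I_j(s)=0 .
\]
Apply (\ref{weak}) to the bounded function $\varphi=q_j\one_{Z_j}$. Since $\varphi\leq q_j$, with equality on $Z_j$, collisions between two cold particles do not increase $I_j$. Collisions between a hot and a cold particle occur at rate $\lesssim\int_{x\in\Omega_j}h\nu_j$. By (\ref{v2}), so do collisions between two hot particles with an outgoing velocity in $Z_j$. Hence
\[
I_j'\lesssim\int_{x\in\Omega_j(t)}h\,\nu_j\,dxdv .
\]
The sets $\Omega_j(t)$ are disjoint, and $\Lambda_j$ decreases in time. Moreover $\Lambda_j^{k-1}\nu_j$ is $\lesssim t^{-k}w_k$ for $t\leq T$, and $\lesssim t^{-3/2}E^{k/2}$ for $t\geq T$. Thus (\ref{boot}) gives
\begin{equation}\label{Ij}
\sum_j\Lambda_j^{k-1}I_j\lesssim\eps\bar t^{\,p-k+1}.
\end{equation}
The part of $Z_j$ where $|q_j|<e$ has measure $\lesssim e|Z_j|$. Optimizing in $e$ gives $\int_{Z_j}\delta\lesssim(|Z_j|I_j)^{1/2}$. Set $\rho_l(t,x)=\int\delta\Lambda^ldv$. Since $\sum_{j\geq0}|Z_j|<\infty$, the Cauchy-Schwarz inequality and (\ref{boot})-(\ref{Ij}) yield
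\begin{equation}\label{L1}
\int\rho_{l_1}(t,x)\,dx\lesssim\chi(t):=(\eps\bar t^{\,p})^{1/4}.
\end{equation}

\step{Second step: pointwise bounds.}
For a collision at $(t,x)$, let $\Sigma^2=\Lambda^2+\Lambda_*^2=\Lambda'^2+\Lambda_*'^2$. Since $y_*-y=tz$, we have $|z|\lesssim\Sigma/\br t$. We claim that the integrand of $R$ is $\lesssim B\delta(w)^\alpha$ for some $w\in\{v_*,v',v'_*\}$ with $\Lambda(w)\gtrsim\Sigma$.

If $\Sigma\leq C\min_u\Lambda(t,x,u)$, all three velocities satisfy $\Lambda\gtrsim\Sigma$. The claim then holds because the integrand vanishes when $f=D^i$. In the opposite case, with $C$ large, (\ref{Lam}) shows that every velocity with $\Lambda\geq\Sigma/2$ is hot, so that $f=\delta$ there. If $v$ lies in a disc, take $w=v_*$. If not, take whichever of $v',v'_*$ has the larger $\Lambda$. This proves the claim.

By (\ref{v1}),
\[
R(v)\lesssim\br t^{-1-\gamma}\int_{\Lambda(w)\gtrsim\Lambda(v)+\br t|v-w|}\frac{\delta(w)^\beta\Lambda(w)^2}{|v-w|}\,dw .
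\]
Let $\beta l\geq6$. On the domain of integration, $\Lambda(w)^{2-\beta l}\lesssim\Lambda(v)^{6-\beta l}(1+\br t|v-w|)^{-4}$. H\"older's inequality gives
\begin{equation}\label{Rl}
R\lesssim\br t^{-3-\gamma+3\beta}\Lambda^{6-\beta l}\rho_l^\beta\leq\br t^{-3/2}\Lambda^{6-\beta l}\rho_l^\beta .
\end{equation}
At the initial time, $\delta\leq\eps s^{p-2}$ and $\Lambda\lesssim1/s$ on the support of $\delta$. Hence $\delta(s)\lesssim\chi(s)\Lambda^{-k}$. Integrate (\ref{dR}) along characteristics, using (\ref{Rl}) with $l=l_1$, and then integrate in $v$. This gives
\begin{align*}
\rho_{l_2}(t,x)&\lesssim\chi(s)+\int_s^t\br\sigma^{-3/2}\int\br v^{-4}\rho_{l_1}(\sigma,x-(t-\sigma)v)^\beta\,dvd\sigma\\
&\lesssim\chi(s)+\int_s^t\br\sigma^{-3/2}(t-\sigma)^{-3\beta}\chi(\sigma)^\beta d\sigma\lesssim\chi(t)^\beta .
\end{align*}
We used H\"older's inequality, (\ref{L1}) and $3\beta<1$. Now (\ref{Rl}) with $l=l_2$ and (\ref{dR}) give $\delta+R\lesssim\chi^{\beta^2}\Lambda^{-l_3}$. By the choice of $k$ and $p$, this proves (\ref{pt}) as long as (\ref{boot}) holds.

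Two consequences will be needed. First, by (\ref{pt}),
\begin{equation}\label{hh}
\int h_*\Lambda_*^2|z|^\gamma dv_*\lesssim\eps^{c_*}\bar t^{\,k}\br t^{-2}\br v .
\end{equation}
Second, consider a collision of two particles in $Z_j$ with a hot outgoing particle, say $q_j'\geq3$. Since $q_j\geq-1$ everywhere, $q_j+q_{j*}\geq2$. We may assume that $q_j\geq1$, so that $f\leq|q_j|\delta$ at $v$. If $v_*\notin S_j$, then $f_*=\delta_*$. If $v_*\in S_j$, then $q'_{j*}=q_j+q_{j*}-q_j'<0$, and $F_i(f'_*)\lesssim(\delta_*')^\alpha$. In both cases there is a further factor bounded by (\ref{pt}). As $\nu_j\lesssim\br t^{-3/2}\Lambda_j^4$ on $Z_j$, these collisions occur at total rate
\[
\lesssim\eps^{c_*}\bar t^{\,k}\br t^{-3/2}\Lambda_j^{4-m}I_j .
\]
Their outgoing particles have $q_j\leq7$. For them $E^{k/2}\lesssim\Lambda_j^{k}$, and $w_k\lesssim\Lambda_j^{k+1}$ if $t\leq1$. By (\ref{Ij}), the weight which these collisions bring to $h$ per unit time is
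\begin{equation}\label{cc}
\lesssim\eps^{1+c_*}\bar t^{\,p+1}\br t^{-3/2}.
\end{equation}

\step{Third step: the interval $[s,T]$.}
Apply (\ref{weak}) to $\varphi=w_k\one_{H^i}$. Collisions between a hot and a cold particle are controlled by (\ref{prod}). A collision between two hot particles produces at most $C(\br V^{k-1}\br{V_*}^2+\br V^2\br{V_*}^{k-1})$, which is controlled by (\ref{hh}). Together with (\ref{cc}), this gives
\[
\mathcal M'\leq\frac{2k+1}t\mathcal M+\frac{K_0}t\|h\|_t+C\eps^{c_*}(\mathcal M+\eps t^p),\qquad\mathcal M(s)\leq K_0\eps s^p,
\]
where $K_0$ is independent of $K_1$. For small $\eps$,
\[
t\mathcal M'\leq(2k+2)\mathcal M+(2K_0+1)\eps t^p .
\]
Since $p\geq2k+3$, we obtain $\mathcal M\leq K_1\eps t^p$ with $K_1=3K_0+1$.

Next we show that $\mathcal E=D_th+\bar\nu h-\one_HKh$ satisfies
\begin{equation}\label{err}
\|\mathcal E\|_t\lesssim\eps t^p .
\end{equation}
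Let $|\varphi|\leq w_1$, and compare (\ref{weak}) for $\varphi\one_{H^i}$ with (\ref{weaklin}) for $\varphi$. Collisions between two cold particles contribute $O(\eps t^p)$ by (\ref{cc}). Collisions between two hot particles contribute $O(\mathcal M)$ by (\ref{hh}). It remains to compare the collisions of a hot particle with a cold one in the two formulas. In each formula, by (\ref{rate}), they contribute at most $C\br Vw_1/t$ per hot particle.

Let $c>0$ be a small constant. In the region $\br X+\br V\geq ct^{-1/12}$, we have
\[
\br Vw_1/t\lesssim t^{\frac{k-3}{12}-1}w_k\leq w_k .
\]
This region thus contributes $O(\mathcal M)$.

In the complementary region, (\ref{pos}) excludes the zones with index $j<0$, on which $|X|\gtrsim t^{-5/8}$. For $i\geq i(s)$ it also excludes the zones with index $j>i$, and all cold partners satisfy $|z|\leq i$. By Lemma \ref{discs}, a partner in a disc has $|z|\gtrsim t^{-1/4}\br X^{-3}\geq c^{-3}$, so that $|z|\geq z_0$. Hence $D^i=\bar D$ and $H^i=H$ at such positions, and $B_i=\bar B$ for partners in a disc. The two formulas then differ only through $f_*-\bar D_*$, $F_i(f')-F(\bar D')$ and $F_i(f'_*)-F(\bar D'_*)$. These are $O(t^k)$ by (\ref{pt}). This region also contributes $O(\mathcal M)$, which proves (\ref{err}).

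Since $h(s)=\eps h^0(s)$ and $G(t,\sigma)\lesssim(t/\sigma)^{p+1/2}$, Duhamel's formula gives
\[
\|h-\eps h^0\|_t\leq C\eps\int_0^t(t/\sigma)^{p+1/2}\sigma^pd\sigma=2C\eps t^{p+1}.
\]
Fix $T$ with $2CT\leq\frac12\min\{1,c_0\}$. By (\ref{seed}), this improves the first bound in (\ref{boot}) and proves (\ref{size}).

\step{Fourth step: the interval $[T,\infty[$.}
Apply (\ref{weak}) to $\varphi=E^{k/2}\one_{H^i}$. In a collision with a cold partner, $E_*\lesssim U_j^2\lesssim E$ by (\ref{Lam}), so that the weight produced is $\lesssim E^{k/2-1}U_j^2$. Use (\ref{large-t}) for these collisions, and (\ref{hh}), (\ref{cc}) for the others. It follows that
\[
\tilde{\mathcal M}'\leq t^{-3/2}\big(K_3\tilde{\mathcal M}+C\eps^{c_*}(\tilde{\mathcal M}+\eps)\big),\qquad\tilde{\mathcal M}(T)\leq K_3\eps,
\]
where $K_3$ is independent of $K_2$. Gronwall's lemma gives $\tilde{\mathcal M}\leq K_2\eps$ for $K_2$ large and then $\eps_0$ small. All the bounds in (\ref{boot}) have been improved, so they hold for all $t\geq s$.\cqfd

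\section{Existence of infinitely many solutions.}\label{s6}

The collision frequencies are trilinear, and are not compact in general. The next lemma shows that they are compact once one factor is fixed. It is a variant of the compactness of the gain term discovered by Lions \cite{Li0}.

\begin{lemma}\label{compact}
Let $g_i^1,g_i^2,g_i^3$ be bounded sequences in $L^\infty(\R^3)$. Assume that one of them is independent of $i$, and that another tends to zero weakly-$*$. Then for every $L$,
\[
\int_{|z|\leq L}B\,g_i^1(v_*)g_i^2(v')g_i^3(v'_*)\,dv_*dn\to0\qquad\text{in }L^1_{loc}(\R^3).
\]
\end{lemma}
\pf{Lemma \ref{compact}}
Integrate against a bounded sequence $g_i^0(v)$ supported in a fixed ball. The four velocities of a collision form a rectangle. The three which carry varying functions form a triangle $u_0,u_1,u_2$, with a right angle at $u_0$. By Carleman's representation, $|z\cdot n|dvdv_*dn$ becomes a multiple of the locally finite measure
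\[
\delta_0\big((u_1-u_0)\cdot(u_2-u_0)\big)\,du_0du_1du_2 ,
\]
where $\delta_0$ is the Dirac mass. The fixed factors are integrable for this measure. They can be approximated in $L^1$ by finite sums of products of compactly supported continuous functions of $u_0$, $u_1$ and $u_2$.

It thus suffices to integrate $G^0_i(u_0)G^1_i(u_1)G^2_i(u_2)$, where the three sequences are bounded and supported in a fixed ball. By symmetry, we may assume that $G_i^0$ or $G^1_i$ tends weakly to zero. For fixed $u_2$, the integral in $(u_0,u_1)$ equals
\[
\int_{S^2}\int_0^\infty\rho\,G_i^0(u_2+\rho e)\,\widetilde G_i^1(e,u_2\cdot e+\rho)\,d\rho de,
\]
where $\widetilde G_i^1$ is the Radon transform of $G^1_i$. By the Fourier slice formula, the Radon transform is compact from $L^2$ of a ball to $L^2(S^2\times\R)$. The integral therefore tends to zero, and dominated convergence in $u_2$ ends the proof.\cqfd

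\pf{Theorem \ref{th1}}
Fix $\eps\in\,]0,\eps_0]$. Take solutions $f_i$ of (\ref{approx}) along a sequence with $s\to0$ and $i\geq i(s)$, $i\to\infty$. Denote their collision frequencies by $\tilde\nu_i$ and $\nu_i$. On any compact set of points $(t,x)$ with $t>0$, we have $D^i=D$ for large $i$, by (\ref{pos}). By (\ref{v2}) and (\ref{pt}), $\tilde\nu_i+\nu_i\lesssim\Lambda^4$. All limits below are taken along subsequences.

\step{First step: strong convergence.}
Let $f_i\rightharpoonup f$ and $F_i(f_i)\rightharpoonup\bar F$ weakly-$*$. Put $\phi_i=f_i-f$ and $\Gamma_i=F_i(f_i)-\bar F$. On each compact set of points $(t,x)$ and for large $i$, (\ref{pt}) gives $|\phi_i|+|\Gamma_i|\leq C\Lambda^{-m}$, with $C$ independent of the compact set.

For $\Theta\in C^1$, both $\Theta(f_i)$ and $D_t\Theta(f_i)$ are locally bounded. By the averaging lemma \cite{GLPS}, the averages of $\Theta(f_i)$ against test functions of $v$ are relatively compact in $L^2_{loc}(dtdx)$. Since $F_i\to F$ uniformly, and $F$ is a uniform limit of $C^1$ functions, the same holds for $F_i(f_i)$. Hence, for a.e. $(t,x)$, $\phi_i$ and $\Gamma_i$ tend to zero weakly-$*$ in $v$.

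Expand $\tilde\nu_i$ and $\nu_i$ using $f_i=f+\phi_i$ and $F_i(f_i)=\bar F+\Gamma_i$. Large values of $|z|$ are uniformly negligible by (\ref{pt}). By Lemma \ref{compact}, the terms containing one or two of the factors $\phi_i,\Gamma_i$ tend to zero in $L^1_{loc}$. The remaining oscillating terms have the integrands $B\phi_i'\phi'_{i*}\Gamma_{i*}$ and $B\phi_{i*}\Gamma_i'\Gamma'_{i*}$. In each, bound the factor at the faster of $v',v'_*$ by $C(1+|v|+|v_*|)^{-m}$. A factor $\phi_i$ is left in both cases. These terms are thus bounded by $C\mathcal R|\phi_i|$, where
\[
\mathcal Rg=\int B\,(g_*+g'+g'_*)(1+|v|+|v_*|)^{-m}dv_*dn .
\]
This is an integral operator, bounded and weakly-$*$ continuous on $L^\infty$. Consequently
\[
|\tilde\nu_i-\tilde\nu_l|+|\nu_i-\nu_l|\leq C\mathcal R(|\phi_i|+|\phi_l|)+o(1),\qquad i,l\to\infty,
\]
with $o(1)$ understood in $L^1_{loc}$.

Off the discs, $\tilde\nu_i=R$ is bounded, and $F'\leq1$. On the discs, if $\eps_0$ is small, $f_i$ and $f_l$ lie in a neighbourhood of $\frac1\alpha$ where $F$ decreases. In both cases,
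\[
\operatorname{sgn}(f_i-f_l)\big(F(f_i)-F(f_l)\big)\tilde\nu_i\leq C|f_i-f_l| .
\]
It follows that
\[
D_t|f_i-f_l|\leq C(|\phi_i|+|\phi_l|)+C\mathcal R(|\phi_i|+|\phi_l|)+o(1).
\]
Integrate along characteristics from a time $\sigma>0$, at which $|f_i-f_l|\lesssim\sigma^m$. Let $l\to\infty$, using weak lower semicontinuity, and then let $i\to\infty$. The weak-$*$ limit $W$ of $|\phi_i|$ satisfies
\[
\|W(t)\|_\infty\leq C\sigma^m+C\int_\sigma^t\|W(t')\|_\infty dt' .
\]
Gronwall's lemma and $\sigma\to0$ give $W=0$. Hence $f_i\to f$ almost everywhere.

\step{Second step: the limit is a strong solution.}
By dominated convergence, $f$ solves (\ref{eqk}) for $t>0$, and $|f-D|^\alpha\lesssim\Lambda^{-m}$. The argument in the second step of Lemma \ref{apriori} applies to $P$ and $P'$, which vanish when $f=D$. It gives
\begin{equation}\label{PP}
P+P'\lesssim\Sigma^{-m},\qquad\text{hence}\qquad Q^\pm(f)\lesssim\Lambda^{4-m}.
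\end{equation}
This proves (\ref{decay}), and $f(t)\to D(0)$ in $L^1$ as $t\to0$. Thus $f^\sharp(t)=f_0+\kappa\int_0^tQ(f)^\sharp$ is continuous in $L^1$. By (\ref{PP}) and dominated convergence, $Q^\pm(f)^\sharp$ is continuous in $L^1$ for $t>0$. It tends to $0=Q^\pm(f_0)$ as $t\to0$. So $f$ is a global strong solution.

\step{Third step: the solutions are distinct.}
The $f_i^\sharp$ are locally equi-Lipschitz in time, so that $f_i(T)\to f(T)$ in $L^1_{loc}$. By (\ref{pt}), we can pass to the limit in (\ref{size}). With $H^+$ the complement of $\bigcup_{j\geq0}Z_j$,
\[
\tfrac12c_0\,\eps T^p\leq\|f(T)\one_{H^+}\|_T\leq2\eps T^p .
\]
For $D$ the middle term vanishes. A rapidly decreasing sequence of values of $\eps$ therefore gives infinitely many distinct solutions. A dilation of $(t,x)$ removes $\kappa$.

Finally, the datum depends only on $\alpha,\gamma,b$ and $m_0$. It therefore also works for each kernel $\mu^{-\gamma}B(\mu|z|,\theta)$, and (\ref{scal}) maps the resulting solutions to solutions for $B$. For large $\mu$, their mass and energy are as small as desired.\cqfd

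\section{Conservation laws and entropy.}\label{s7}

\pf{Theorem \ref{th2}}
By (\ref{PP}), $B(P+P')(1+|v|^2+|v_*|^2)$ is integrable in all variables on bounded time intervals. The symmetrization (\ref{weak}) is then valid for $Q$, and gives $\int Q(f)\varphi\,dv=0$ for $\varphi=1,v,|v|^2$. The global conservation laws follow by integration along characteristics. The local ones hold in the sense of distributions for $t>0$. Indeed, the fluxes are locally bounded there, since only finitely many discs meet a compact set of points $(t,x)$.

For $0<e<\frac12$, let $\Psi_e$ be a primitive of $\log\frac{F(u)+e}{u+e}$. Let $P_e$ and $P_e'$ be obtained from $P$ and $P'$ by adding $e$ to each of their four factors. Then
\[
\frac d{dt}\int\big(\Psi_e(f)-\Psi_e(D)\big)dxdv=\frac14\int B(P'-P)\log\frac{P_e'}{P_e}\,dndv_*dvdx .
\]
We have $|\Psi_e(f)-\Psi_e(D)|\lesssim|f-D|^{1/2}$ uniformly in $e$, and $\Psi(0)=\Psi(\frac1\alpha)=0$. Hence the integral on the left converges to $\int\Psi(f)\,dxdv$ as $e\to0$.

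If $P'>P$ and $P'_e<P_e$, then
\[
(P'-P)\log(P_e/P'_e)\leq P_e-P_e'\leq P_e-P\lesssim e,
\]
and the opposite case is symmetric. The negative part of $(P'-P)\log(P'_e/P_e)$ is therefore
\[
\lesssim\min\{e,(P+P')|\log e|\}\lesssim(e|\log e|)^{1/2}\Sigma^{-m/2}.
\]
Since $m\geq30$, its integral against $B$ tends to zero. Fatou's lemma for the positive part proves the entropy inequality.\cqfd

By Lemma \ref{discs}, $D$ is also a collisionless solution for negative times. At time $-1$, by (\ref{square}), the velocities of the $j$-th disc at any point fill a ball of radius $\lesssim\ell_j$ and have size $\asymp U_j$. Hence
\[
\sup_x\int(1+|v|^2)D(-1,x,v)\,dv\lesssim\sup_{j\geq0}\ell_j^3U_j^2<\infty .
\]
Following $D$ on $[-1,0]$, and then any solution of Theorem \ref{th1}, gives infinitely many global strong solutions from the datum $D(-1)$. They coincide for one unit of time and then separate.

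\end{document}
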